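# On complete reducibility of tensor products of irreducible Yangian modules

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathfrak g$ be a complex simple Lie algebra of type $A$, $D$ or $E$, and let $\mathrm Y=\mathrm Y(\mathfrak g)$ be its Yangian [D]. The Hopf algebra $\mathrm Y$ has a one-parameter group of shift automorphisms $\tau_z$. We write $V(z)$ for the pullback of a module $V$ through $\tau_z$. This article concerns the tensor products

$$V_1\otimes\dots\otimes V_k \tag{0.1}$$

of arbitrary irreducible finite-dimensional $\mathrm Y$-modules.

For two such modules $U$ and $V$ there is a unique intertwiner
$$R_{UV}(z):U(z)\otimes V\longrightarrow V\otimes U(z)$$
which is rational in $z$ and preserves the product of the highest vectors. Let $o(U,V)\ge0$ be the order of its pole at $z=0$, and let $I_{UV}$ be its leading Laurent coefficient there. Put $d(U,V)=o(U,V)+o(V,U)$. The operator $I_{UV}$ is invertible exactly when $d(U,V)=0$. For the factors of (0.1) we use the abbreviations $I_{ij}$ and $d_{ij}$.

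Nazarov and Tarasov considered the modules over $\mathrm Y(\mathfrak{gl}_N)$ attached to skew Young diagrams. For these they proved that (0.1) is irreducible if and only if every $I_{ij}$ with $i<j$ is invertible [NT, Theorem 4.8]. They deduced that irreducibility can be tested on pairs of factors. Hernandez [H] extended this last statement to all irreducible modules over quantum affine algebras.

The criterion itself was extended by Kang, Kashiwara, Kim and Oh [KKKO] to real modules, that is, to modules with irreducible tensor square. For arbitrary irreducible modules it is false, as an example of Leclerc [L] shows. This leaves the question of what the invertibility of the $I_{ij}$ implies in general.

We prove that it implies complete reducibility. More generally, *the module* (0.1) *always has a filtration with at most*
$$1+\sum_{i<j}d_{ij}$$
*non-zero layers, all of them semisimple*; see Theorem 4.3. Nothing is assumed about the factors except their irreducibility. It follows that (0.1) is irreducible if and only if it is indecomposable and all the $I_{ij}$ are invertible; see Theorem 4.4. For the modules of [NT] the indecomposability is then automatic, so the theorem of Nazarov and Tarasov is a special case.

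Our filtration is the Jantzen filtration defined by the $R$-matrix, and Theorem 4.2 determines its layers. In particular, it determines $o(U,V)$ for every pair of irreducible modules. For the quantum affine modules that come from cluster monomials, these orders were computed by Cao, Fujita and Murakami [CFM].

Two earlier works are especially close to ours. Fujita and Hernandez [FH], following Grojnowski, described Jantzen filtrations on tensor products of *fundamental* modules over simply-laced quantum loop algebras. They used hyperbolic restriction on graded quiver varieties, together with the hard Lefschetz theorem of Bernstein and Lunts [BL] for a contracting action of $\mathbb C^\times$. We follow their plan of identifying a Jantzen filtration with a filtration by cohomological degree.

Droschl [Dr1] applied hyperbolic restriction to representations of $p$-adic $GL_n$ induced from *arbitrary* irreducible ones. He obtained, in particular, the pole orders and the composition factors of the image of the leading coefficient; see also [Dr2, Theorem 2.1]. Under Schur–Weyl duality this setting corresponds to $\mathfrak g=\mathfrak{sl}_N$, and we claim no priority for that case of Theorem 4.2. There a partial Fourier transform, adapted to the linear space of representations of the type $A$ quiver, leads back to a contracting action [Dr2, Section 4.3].

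Our new tool is a hard Lefschetz theorem for an *arbitrary* linear action of $\mathbb C^\times$, Theorem 2.1. It needs no Fourier transform, so it applies to sheaves on singular quiver varieties. We prove it by adding many coordinates of weight one and comparing the two geometric quotients of the enlarged space. To our knowledge Theorem 2.1 is new, as are Theorems 4.2–4.4 in types $D$ and $E$. We do not treat non-simply-laced $\mathfrak g$.

Section 1 contains the necessary linear algebra, and Section 2 the Lefschetz theorem. In Section 3 we realize (0.1) by hyperbolic restriction. The main theorems are proved in Section 4.

## 1. Jantzen filtration of a lattice

Put $O=\mathbb C[[z]]$ and $K=\mathbb C((z))$. Take two $O$-lattices $\Lambda,\Lambda'$ in a finite-dimensional $K$-vector space. For $s\in\mathbb Z$, let $J^s(\Lambda,\Lambda')$ be the image of $\Lambda\cap z^s\Lambda'$ in $\Lambda/z\Lambda$. These subspaces form the decreasing *Jantzen filtration*, with layers $\operatorname{gr}^s=J^s/J^{s+1}$.

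If an algebra acts $K$-linearly and preserves both lattices, then it preserves the filtration. Multiplying $\Lambda'$ by a non-zero element of $K$ only shifts the numbering.

**Proposition 1.1.** *Let $\alpha,\beta$ be the least integers with $z^\alpha\Lambda\subset\Lambda'$ and $z^\beta\Lambda'\subset\Lambda$. The least and the greatest $s$ with $\operatorname{gr}^s\ne0$ are $-\alpha$ and $\beta$. The layer $\operatorname{gr}^{-\alpha}$ is isomorphic to the image of the map $\Lambda/z\Lambda\to\Lambda'/z\Lambda'$ induced by $z^\alpha$.*

*Proof.* Choose a basis $\{e_p\}$ of $\Lambda$ and integers $s_p$ such that $\{z^{-s_p}e_p\}$ is a basis of $\Lambda'$. Then $J^s$ is spanned by the images of the $e_p$ with $s_p\ge s$. We have $-\alpha=\min s_p$ and $\beta=\max s_p$. The kernel of the map induced by $z^\alpha$ is $J^{-\alpha+1}$. $\square$

We use the same definitions for graded free $\mathbb C[z]$-modules of finite rank, with $\deg z=2$. Extending scalars to $O$ does not change the filtration.

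**Proposition 1.2.** *Let $M'\subset M$ be such graded modules, with $M'\subset zM$. Put $Q=M/M'$, and suppose that*
$$z^r:Q_{-1-r}\longrightarrow Q_{-1+r}\quad\text{is bijective for every }r\ge0. \tag{1.1}$$
*Then $J^s(M,M')=(M/zM)_{\ge s}$ for every $s$.*

*Proof.* By (1.1), $Q$ is a finite direct sum of graded cyclic modules. A summand generated in degree $n$ has $n\le-1$ and is isomorphic to $\mathbb C[z]/(z^{-n})$. Since $M'\subset zM$, we have $M/zM=Q/zQ$.

For $s\le0$, the module $M\cap z^sM'$ is the preimage of the kernel of $z^{-s}$ in $Q$. The image of this kernel in $Q/zQ$ is spanned by the generators with $-n\le-s$, as required. For $s>0$ both sides are zero. $\square$

## 2. Lefschetz theorem for hyperbolic restriction

All sheaves have complex coefficients, and all functors are derived. Put $T=\mathbb C^\times$. Then $H_T^*(\mathrm{pt})=\mathbb C[z]$, where $z$ is either of the two integral generators of degree two. We work in the equivariant derived categories $D^b_T$ of [BL]. A complex is *semisimple* if it is a direct sum of shifted simple perverse sheaves.

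Let $p$ be a $T$-invariant map to a variety with trivial action. We denote by $p_\bullet$ the direct image from the Borel construction, and put
$$\mathcal H(p,\mathcal K)=\bigoplus_n{}^{\mathrm p}\!H^n(p_\bullet\mathcal K).$$
This is a graded perverse sheaf, on which $z$ acts with degree two.

Let $E$ be a finite-dimensional linear representation of $T$, with fixed subspace $E^0$. Let $E^+$ and $E^-$ be the sums of the weight spaces of non-negative and of non-positive weights. Write $j_\pm:E^\pm\to E$ for the inclusions and $q_\pm:E^\pm\to E^0$ for the projections. The functors of *hyperbolic restriction* are
$$\operatorname{Res}^\pm=q_{\pm*}\,j_\pm^!:\ D^b_T(E)\longrightarrow D^b_T(E^0).$$

Take a smooth $T$-variety $X$, possibly disconnected, and an equivariant projective map $\pi:X\to E$. The decomposition theorem gives
$$\mathcal L:=\pi_*\mathbb C_X\cong\bigoplus_b\mathcal F_b\otimes L_b. \tag{2.1}$$
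Here the $\mathcal F_b$ are pairwise non-isomorphic simple perverse sheaves, and the $L_b$ are non-zero graded vector spaces. Put $\mathcal F=\bigoplus_b\mathcal F_b$.

The Białynicki-Birula decomposition and Braden's purity theorem give
$$\operatorname{Res}^\pm\mathcal L\cong\bigoplus_F\pi_*\mathbb C_F[n_F^\pm]. \tag{2.2}$$
Here $F$ runs over the components of $X^T$, and the $n_F^\pm$ are integers. See [B], and [FH, Theorem 5.7] for the equivariant form of Braden's theorem. In particular, all the $\operatorname{Res}^\pm\mathcal F_b$ are semisimple.

Fix a simple perverse sheaf $\mathcal S$ on $E^0$. For any sum $\mathcal K$ of shifts of the $\mathcal F_b$, put
$$M^\pm(\mathcal K)=\operatorname{Hom}\bigl(\mathcal S,\mathcal H(\mathrm{id},\operatorname{Res}^\pm\mathcal K)\bigr).$$
This is a graded module over $\operatorname{Ext}_T^*(\mathcal K,\mathcal K)$.

Since $T$ acts trivially on $E^0$, every simple perverse sheaf $\mathcal S'$ on $E^0$ satisfies $\mathcal H(\mathrm{id},\mathcal S')=\mathcal S'\otimes\mathbb C[z]$. Hence $M^\pm(\mathcal K)$ is free over $\mathbb C[z]$. It has one generator of degree $s$ for each summand $\mathcal S[-s]$ of $\operatorname{Res}^\pm\mathcal K$. We write $M[m]_n=M_{n+m}$ for the shift of grading.

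**Theorem 2.1.** *For all sufficiently large $m$ there is an exact sequence of graded $\operatorname{Ext}^*_T(\mathcal F,\mathcal F)$-modules*
$$0\longrightarrow M^-(\mathcal F)[-m]\longrightarrow M^+(\mathcal F)[m]\longrightarrow Q\longrightarrow0$$
*in which $Q$ satisfies* (1.1).

*Proof.* I. Put $\widetilde E=E\oplus\mathbb C^m$, where $T$ acts on $\mathbb C^m$ with weight one. Let $\widetilde{\mathcal F}$ be the pullback of $\mathcal F$ to $\widetilde E$, shifted by $[m]$. It is a semisimple perverse sheaf. We have
$$\widetilde E^0=E^0,\qquad \widetilde E^+=E^+\oplus\mathbb C^m,\qquad \widetilde E^-=E^-.$$
Homotopy invariance for the sign $+$, and the Thom isomorphism for the sign $-$, give natural isomorphisms
$$\operatorname{Res}^\pm\widetilde{\mathcal F}\cong\operatorname{Res}^\pm\mathcal F[\pm m]. \tag{2.3}$$

Consider the quotient map $p:\widetilde E\to B=\operatorname{Spec}\mathbb C[\widetilde E]^T$. It embeds $E^0$ in $B$ as a closed subvariety, and on $\widetilde E^\pm$ it is the projection to $E^0$.

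Suppose a vector has a non-zero coordinate of positive weight and a non-zero coordinate of negative weight. Some invariant monomial in these two coordinates is then non-zero at this vector and vanishes on $E^0$. Therefore
$$p^{-1}(E^0)=\widetilde E^+\cup\widetilde E^-. \tag{2.4}$$

II. Put $U_\pm=\widetilde E\setminus\widetilde E^\mp$. The group $T$ acts on $U_\pm$ with finite stabilizers, and there are geometric quotients $g_\pm:U_\pm\to B_\pm$. The maps $B_\pm\to B$ are projective. The class $z\in H^2_T(U_\pm)=H^2(B_\pm)$ is a non-zero rational multiple of a relatively ample class [T, Section 1].

We claim that $g_{\pm\bullet}\widetilde{\mathcal F}[-1]$ is a semisimple perverse sheaf. The set $U_\pm$ is covered by open sets $\{\xi\ne0\}$, where $\xi$ is a coordinate of non-zero weight. Such a set equals $T\times_\mu\Sigma$, where $\Sigma=\{\xi=1\}$ and $\mu$ is a finite cyclic group.

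Over $\Sigma/\mu$, the functor $g_{\pm\bullet}[-1]$ is a composition of three operations: restriction to $\Sigma$ shifted by $[-1]$, direct image under a finite map, and taking $\mu$-invariants. Each operation is perverse exact and commutes with intermediate extension. Hence the intersection complex of a simple equivariant local system goes either to the intersection complex of its descent or to zero. This proves the claim; compare [BL, Theorem 9.1].

Now apply the decomposition theorem and the relative hard Lefschetz theorem to $B_\pm\to B$. These are in [BBD] for sheaves of geometric origin, and in [Mo] for all semisimple perverse sheaves. They show that
$$\mathcal Q^\pm=\mathcal H(p|_{U_\pm},\widetilde{\mathcal F})$$
is semisimple and lies in finitely many degrees, and that
$$z^r:\mathcal Q^\pm_{-1-r}\xrightarrow{\ \sim\ }\mathcal Q^\pm_{-1+r}\qquad(r\ge0). \tag{2.5}$$

Put $\mathcal P=\mathcal H(p,\widetilde{\mathcal F})$ and $\mathcal M^\pm=\mathcal H(\mathrm{id},\operatorname{Res}^\pm\widetilde{\mathcal F})$, and regard the latter as sheaves on $B$. The closed set $\widetilde E^\pm$ and its complement $U_\mp$ give a long exact sequence with terms $\mathcal M^\pm$, $\mathcal P$ and $\mathcal Q^\mp$.

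The connecting maps commute with $z$. Since $z$ is nilpotent on $\mathcal Q^\mp$ and injective on $\mathcal M^\pm$, they vanish. We obtain two exact sequences
$$0\longrightarrow\mathcal M^\pm\longrightarrow\mathcal P\longrightarrow\mathcal Q^\mp\longrightarrow0. \tag{2.6}$$

III. We show that for large $m$ no simple constituent of $\mathcal Q^-$ is supported on $E^0$. Let $i:E^0\to B$ be the embedding. By (2.4),
$$U_-\cap p^{-1}(E^0)=E^-\setminus E^0,$$
and this set does not depend on $m$. Base change and the Thom isomorphism give
$$i^!\,(p|_{U_-})_\bullet\widetilde{\mathcal F}\cong\mathcal K[-m],$$
where $\mathcal K$ is bounded below and independent of $m$. For large $m$ the right hand side has no perverse cohomology in negative degrees.

Suppose that a constituent supported on $E^0$ occurs in $\mathcal Q^-_n$. By the decomposition theorem it is, up to shift, a direct summand of $(p|_{U_-})_\bullet\widetilde{\mathcal F}$. So it also occurs in ${}^{\mathrm p}\!H^n(\mathcal K[-m])$, and $n\ge0$. By (2.5) the same constituent occurs in degree $-2-n$, so $-2-n\ge0$ as well. This is impossible.

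IV. The sheaf $\mathcal M^-$ is supported on $E^0$. By step III, the composition $\mathcal M^-\to\mathcal P\to\mathcal Q^-$ is therefore zero. Thus $\mathcal M^-\subset\mathcal M^+$ inside $\mathcal P$, and (2.6) yields an exact sequence
$$0\longrightarrow\mathcal M^-\longrightarrow\mathcal M^+\longrightarrow\mathcal Q^+\longrightarrow\mathcal Q^-\longrightarrow0.$$
Its terms are semisimple in each degree, so it stays exact after applying $\operatorname{Hom}(\mathcal S,-)$. The last term then disappears by step III.

By (2.3) and (2.5) we get the required sequence, with $Q=\operatorname{Hom}(\mathcal S,\mathcal Q^+)$. The inclusions of the $\mathcal M^\pm$ in $\mathcal P$ and the map $\mathcal P\to\mathcal Q^+$ come from adjunction morphisms. Hence all our maps commute with $\operatorname{Ext}_T^*(\mathcal F,\mathcal F)$. $\square$

Now put $\mathcal A=\operatorname{Ext}^*_T(\mathcal L,\mathcal L)$. By (2.1),
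$$\mathcal A=\bigoplus_{b,b'}\operatorname{Ext}_T^*(\mathcal F_b,\mathcal F_{b'})\otimes\operatorname{Hom}(L_b,L_{b'}).$$
There are no negative extensions between perverse sheaves. So the terms with $\operatorname{Ext}^{>0}_T$ form an ideal $\mathcal A_+$, and
$$\mathcal A/\mathcal A_+=\bigoplus_b\operatorname{End}L_b.$$
In this way each $L_b$ is a simple $\mathcal A$-module. Let $c_{b,s}$ be the multiplicity of $\mathcal S[-s]$ in $\operatorname{Res}^+\mathcal F_b$.

**Corollary 2.2.** *After inverting $z$, the $\mathcal A$-modules $M^+(\mathcal L)$ and $M^-(\mathcal L)$ can be identified so that, for all $s$, there are isomorphisms of $\mathcal A$-modules*
$$\operatorname{gr}^s\bigl(M^+(\mathcal L),M^-(\mathcal L)\bigr)\cong\bigoplus_bL_b^{\oplus c_{b,s}}.$$

*Proof.* Take $m$ so large that every generator of $M^+(\mathcal F)[m]$ has negative degree, and every generator of $M^-(\mathcal F)[-m]$ has positive degree. Then the embedding of Theorem 2.1 has its image in $zM^+(\mathcal F)[m]$, and Proposition 1.2 applies.

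Identify the two localized modules by $z^{-m}$ times this embedding. In the unshifted grading we get
$$J^s\bigl(M^+(\mathcal F),M^-(\mathcal F)\bigr)=\bigl(M^+(\mathcal F)/z\bigr)_{\ge s}.$$

The identification commutes with the projectors onto the $\mathcal F_b$, and with all extensions between them. It therefore induces an $\mathcal A$-linear identification for $M^\pm(\mathcal L)=\bigoplus_bM^\pm(\mathcal F_b)\otimes L_b$. The resulting filtration is
$$J^s=\bigoplus_b\bigl(M^+(\mathcal F_b)/z\bigr)_{\ge s}\otimes L_b.$$
It satisfies $\mathcal A_+J^s\subset J^{s+1}$, and the corollary follows. $\square$

## 3. Geometric model of a tensor product

From now on fix integers $a_1>\dots>a_k$ and irreducible $\mathrm Y$-modules $V_1,\dots,V_k$. The automorphism $\tau_z$ depends polynomially on $z$. So we can form the modules
$$\Lambda^+=V_1(a_1z)\otimes_O\dots\otimes_OV_k(a_kz),\qquad \Lambda^-=V_k(a_kz)\otimes_O\dots\otimes_OV_1(a_1z),$$
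which are free over $O$. The quotient $\Lambda^+/z\Lambda^+$ is (0.1).

It is well known that these tensor products are irreducible for generic complex values of $z$; see for instance [GW]. By Burnside's theorem, $\Lambda^\pm\otimes_OK$ are absolutely irreducible.

We now recall the results on quiver varieties that we need. For a framing vector $w$, let $\mathfrak M=\mathfrak M(w)$ be the disjoint union of Nakajima's smooth quiver varieties of type $\mathfrak g$. Let $\pi:\mathfrak M\to\mathfrak M_0$ be the projective map to the affine quiver variety. Put
$$\mathfrak L(w)=\pi^{-1}(0),\qquad Z=\mathfrak M\times_{\mathfrak M_0}\mathfrak M.$$

These varieties carry an action of $\mathbb T=H\times\mathbb C^\times$. Here $H$ is the framing torus, with Lie algebra $\mathfrak h$, and the second factor contracts $\mathfrak M_0$ to $0$.

Write $\mathsf H(C)$ for the $\mathbb T$-equivariant Borel–Moore homology of $C$, with the equivariant parameter of the second factor specialized to $\hbar=1$. This is a module over $\mathbb C[\mathfrak h]$. For $\sigma$ in $\mathfrak h$ or in $\mathfrak h\otimes O$, its specialization at $\sigma$ is denoted by $\mathsf H(C)_\sigma$.

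The next two facts are due to Nakajima [N1, Sections 7, 13, 14] for quantum loop algebras, and to Varagnolo [V] for Yangians.

**(A)** There is a homomorphism from $\mathrm Y$ to the convolution algebra $\mathsf H(Z)$. Hence $\mathsf H(\pi^{-1}(C))$ is a $\mathrm Y$-module for every closed invariant $C\subset\mathfrak M_0$.

The equivariant homology of $\mathfrak L(w)$ is even and free, and satisfies the Künneth formula. For $\sigma\in\mathfrak h$, the *standard module* $S_\sigma=\mathsf H(\mathfrak L(w))_\sigma$ is a highest weight module. Its top weight space is spanned by the class of the one-point component of $\mathfrak M$ with dimension vector zero. Every irreducible $\mathrm Y$-module is the irreducible quotient $V_\sigma$ of some $S_\sigma$. With a suitable sign of the coordinates on $\mathfrak h$, adding the same parameter $c$ to all coordinates of $\sigma$ replaces $S_\sigma$ by $S_\sigma(c)$.

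**(B)** Let $\mathbb T_\sigma$ be the smallest subtorus whose Lie algebra contains the specialization point $(\sigma,1)$. Put $X_\sigma=\mathfrak M^{\mathbb T_\sigma}$ and $\mathcal L_\sigma=\pi_*\mathbb C_{X_\sigma}$. Localization gives a homomorphism
$$\mathrm Y\longrightarrow\operatorname{Ext}^*(\mathcal L_\sigma,\mathcal L_\sigma).$$
The multiplicity space of every simple perverse sheaf occurring in $\mathcal L_\sigma$ is an irreducible $\mathrm Y$-module. The multiplicity space of the skyscraper sheaf $\delta$ at $0$ is $V_\sigma$.

Choose $w_j$ and $\sigma_j$ so that $V_j=V_{\sigma_j}$. Put $w=w_1+\dots+w_k$ and $\sigma=(\sigma_1,\dots,\sigma_k)$. Let $a\in\mathfrak h$ have all its coordinates in the $j$-th group equal to $a_j$. Let $T$ act through the cocharacter $a$ or its inverse, and let $z$ be the coordinate on $\mathbb Ca$. Then
$$\mathfrak M^T=\prod_j\mathfrak M(w_j).$$
On this set $\pi$ factors through the direct sum map $\kappa:\prod_j\mathfrak M_0(w_j)\to\mathfrak M_0$. The map $\kappa$ is finite, and $\kappa^{-1}(0)=\{0\}$. In particular $\mathfrak L(w)^T=\prod_j\mathfrak L(w_j)$; see [N2].

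The third fact is due to Maulik and Okounkov [MO, Chapters 3–5 and 10]. The agreement of their action and coproduct with those of Varagnolo and Drinfeld is established in [Mc].

**(C)** For each sign there is an invariant cycle in $\mathfrak M\times\mathfrak M^T$, proper over $\mathfrak M$, called the *stable envelope*. It is supported on pairs $(x,y)$ with $\lim_{t\to0}\pi(t^{\pm1}x)=\pi(y)$.

The components $F$ of $\mathfrak M^T$ can be ordered so that the attracting sets of any initial segment have a closed union. Over $F$, the cycle is supported on the attracting sets of the components $F'\le F$. On the attracting set of $F$ itself it is, up to sign, the graph of the limit map.

With suitable signs, the two cycles define $\mathrm Y$-homomorphisms to $\mathsf H(\mathfrak M)$ from the tensor products of the modules $\mathsf H(\mathfrak M(w_j))$, taken in the two opposite orders. We parametrize $T$ so that the sign $+$ corresponds to the order $1,\dots,k$.

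Let $\mathfrak Z^\pm$ be the closed set of $x\in\mathfrak M$ with $\lim_{t\to0}\pi(t^{\pm1}x)=0$. The following consequence of (C) is the homology version of Nakajima's tensor product theorem [N2].

**Proposition 3.1.** *There is an isomorphism of $\mathrm Y\otimes O$-modules*
$$\mathsf H(\mathfrak Z^+)_{\sigma+za}\cong S_{\sigma_1}(a_1z)\otimes_O\dots\otimes_OS_{\sigma_k}(a_kz).$$
*The same holds for $\mathfrak Z^-$, with the order of the factors reversed.*

*Proof.* Since $\pi$ is proper, $\mathfrak Z^\pm$ is the attracting set of $\mathfrak L(w)^T$. It is therefore filtered by closed subsets whose successive differences are affine bundles over the sets $F\cap\mathfrak L(w)$. By (A), its equivariant homology is free, with a filtration whose quotients are the homologies of these sets.

By the support conditions in (C), convolution with the stable envelope defines a map
$$\mathsf H(\mathfrak L(w)^T)\longrightarrow\mathsf H(\mathfrak Z^\pm).$$
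This map is triangular, with Thom isomorphisms on the diagonal up to sign. Hence it is bijective.

Both $\mathfrak L(w)^T$ and $\mathfrak Z^\pm$ contain all the $\mathbb T$-fixed points of $\mathfrak M$. By freeness and the localization theorem, their homologies embed in $\mathsf H(\mathfrak M^T)$ and $\mathsf H(\mathfrak M)$ respectively. So our map is $\mathrm Y$-linear by (C). It remains to specialize at $\sigma+za$ and use (A). $\square$

Embed $\mathfrak M_0$ equivariantly as a closed subvariety of a linear representation $E$ of $\mathbb T$, sending $0$ to $0$. We apply Section 2 with $X=X_\sigma$ and $\mathcal S=\delta$. Then $\mathcal A$ is the $T$-equivariant convolution algebra of $Z^{\mathbb T_\sigma}$; see [CG, Section 8.6].

Restrict the equivariance to $\mathbb T_\sigma\times T$, and specialize at $\sigma+za$. The weights of the normal bundle to $X_\sigma$ do not vanish at $(\sigma,1)$, so its Euler class becomes invertible over $O$. Localization for convolution algebras (compare [CG, Section 5.11]) now gives a homomorphism
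$$\mathrm Y\longrightarrow\mathcal A\otimes_{\mathbb C[z]}O. \tag{3.1}$$
It also gives isomorphisms of $\mathrm Y\otimes O$-modules
$$\mathsf H(\mathfrak Z^\pm)_{\sigma+za}\cong H^T_*(\mathfrak Z^\pm\cap X_\sigma)\otimes_{\mathbb C[z]}O. \tag{3.2}$$

Setting $z=0$ in (3.1) and forgetting the equivariance recovers the homomorphism in (B). Thus every simple $\mathcal A$-module $L_b$ is irreducible over $\mathrm Y$.

**Proposition 3.2.** *With the action* (3.1), *there are isomorphisms of $\mathrm Y\otimes O$-modules*
$$M^\pm(\mathcal L)\otimes_{\mathbb C[z]}O\cong\Lambda^\pm.$$

*Proof.* We treat the sign $+$; the other case is the same. Let $S$ be the tensor product of standard modules in Proposition 3.1. Put $M=M^+(\mathcal L)\otimes_{\mathbb C[z]}O$.

I. By base change,
$$H^T_*(\mathfrak Z^+\cap X_\sigma)=\bigoplus_n\operatorname{Hom}\bigl(\delta,\mathrm{id}_\bullet\operatorname{Res}^+\mathcal L[n]\bigr).$$
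The functor ${}^{\mathrm p}\!H^0$ gives an $\mathcal A$-linear map from the right hand side to $M^+(\mathcal L)$. This map is surjective, because $\mathrm{id}_\bullet\operatorname{Res}^+\mathcal L$ is the direct sum of its shifted perverse cohomology sheaves. By Proposition 3.1 and (3.2), $M$ is an $O$-free quotient of $S$.

II. The rank of $M$ is the total multiplicity of the shifts of $\delta$ in $\operatorname{Res}^+\mathcal L$. We have $X_\sigma^T=\prod_jX_{\sigma_j}$. By (2.2), the rank therefore equals the corresponding multiplicity in
$$\kappa_*(\mathcal L_{\sigma_1}\boxtimes\dots\boxtimes\mathcal L_{\sigma_k}).$$
A finite map takes a simple perverse sheaf to a sum of simple perverse sheaves whose supports all equal the image of its support. Since $\kappa^{-1}(0)=\{0\}$, only $\delta\boxtimes\dots\boxtimes\delta$ contributes. By (B),
$$\operatorname{rank}M=\dim V_1\cdots\dim V_k=\operatorname{rank}\Lambda^+.$$
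The one-point component of $\mathfrak M$ gives a summand $\delta$ of $\mathcal L$, and $M^+(\delta)=\mathbb C[z]$. So the top weight of $S$ occurs in $M$.

III. The top weight space of $S\otimes_OK$ is one-dimensional. Let $S'$ be the sum of all submodules of $S\otimes_OK$ in which this weight does not occur. The quotient $\Lambda^+\otimes_OK$ is irreducible and contains the top weight, so the kernel of the map onto it is $S'$.

By step II, the kernel of the map onto $M\otimes_OK$ is contained in $S'$ and has the same dimension. Hence it equals $S'$. Since $M$ and $\Lambda^+$ are torsion-free, both are isomorphic to $S/(S\cap S')$. $\square$

## 4. Complete reducibility of Yangian modules

Let $U$ and $V$ be irreducible. The modules $U(z)\otimes V$ and $V\otimes U(z)$ over $\mathbb C(z)$ are absolutely irreducible and have the same highest weight. This gives the existence and uniqueness of $R_{UV}(z)$, and also the relation
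$$R_{VU}(-z)\,R_{UV}(z)=1. \tag{4.1}$$

**Proposition 4.1.** *The operator $I_{UV}$ is invertible if and only if $d(U,V)=0$. If $d(U,V)>0$, then $I_{VU}I_{UV}=0$.*

*Proof.* Compare the coefficients of $z^{-d(U,V)}$ in (4.1), and note that $I_{VU}\ne0$. $\square$

Compose the operators $R_{V_iV_j}((a_i-a_j)z)$ with $i<j$ along a reduced word for the longest permutation. The result is an isomorphism
$$R:\Lambda^+\otimes_OK\longrightarrow\Lambda^-\otimes_OK$$
which preserves the product of the highest vectors. It defines the Jantzen filtration $J^s=J^s(\Lambda^+,R^{-1}\Lambda^-)$ of
$$W=V_1\otimes\dots\otimes V_k$$
by submodules. Recall that $c_{b,s}$ is now the multiplicity of $\delta[-s]$ in $\operatorname{Res}^+\mathcal F_b$.

**Theorem 4.2.** *For any irreducible finite-dimensional $\mathrm Y(\mathfrak g)$-modules $V_1,\dots,V_k$, every layer of the Jantzen filtration of $W$ is semisimple. More precisely,*
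$$J^s/J^{s+1}\cong\bigoplus_bL_b^{\oplus c_{b,s}},$$
*where the $L_b$ are irreducible $\mathrm Y(\mathfrak g)$-modules.*

*Proof.* Corollary 2.2 and Proposition 3.2 give a $\mathrm Y$-linear isomorphism $\Lambda^+\otimes_OK\to\Lambda^-\otimes_OK$ whose Jantzen filtration has the stated layers. The $L_b$ are irreducible by (B).

By absolute irreducibility, this isomorphism is a multiple of $R$ by a non-zero element of $K$. So the two filtrations agree up to a shift of numbering. The top weight of $W$ lies in layer $0$ of both: for $R$ by its normalization, and for the other because $\operatorname{Res}^+\delta=\delta$. Hence the shift is zero. $\square$

We can now prove our main result.

**Theorem 4.3.** *For any irreducible finite-dimensional $\mathrm Y(\mathfrak g)$-modules $V_1,\dots,V_k$, the Loewy length of $V_1\otimes\dots\otimes V_k$ is at most $1+\sum_{i<j}d(V_i,V_j)$. In particular, this tensor product is semisimple whenever all the $I_{ij}$ with $i<j$ are invertible.*

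*Proof.* The pole of $R$ at $z=0$ has order at most $\alpha=\sum_{i<j}o(V_i,V_j)$. By (4.1), the pole of $R^{-1}$ has order at most $\beta=\sum_{i<j}o(V_j,V_i)$.

By Proposition 1.1, the layer $J^s/J^{s+1}$ vanishes unless $-\alpha\le s\le\beta$. Each of these $1+\alpha+\beta$ layers is semisimple by Theorem 4.2. The last assertion follows from Proposition 4.1. $\square$

**Theorem 4.4.** *The module $V_1\otimes\dots\otimes V_k$ is irreducible if and only if it is indecomposable and all the $I_{ij}$ with $i<j$ are invertible.*

*Proof.* The *if* part follows from Theorem 4.3.

Conversely, suppose that $W$ is irreducible. The products of the $V_j$ in different orders are reductions of lattices in isomorphic modules over $K$. They have the same composition factors, so all of them are irreducible.

Placing $V_i$ and $V_j$ next to each other, we see that $V_i\otimes V_j$ is irreducible. The non-zero intertwiner $I_{ij}$ is then injective, and hence invertible. $\square$

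These theorems hold for $\mathrm Y(\mathfrak{gl}_N)$ too. That algebra is the tensor product of its Hopf subalgebra $\mathrm Y(\mathfrak{sl}_N)$ and its centre. The centre is generated by the coefficients of a group-like series [MNO], so it acts by scalars on (0.1).

We record some consequences, and then the limits of Theorem 4.3.

(a) The image of $I_{UV}$ is semisimple for all irreducible $U$ and $V$. The integers $-o(U,V)$ and $o(V,U)$ are the least and the greatest $s$ for which some $c_{b,s}$ is non-zero. Both statements follow from Theorem 4.2 with $(a_1,a_2)=(1,0)$ and Proposition 1.1. Up to normalization, the polynomials $\sum_sc_{b,s}t^s$ are the structure constants of the quantum Grothendieck ring of [VV].

(b) If $I_{VV}$ is invertible, then every tensor power of $V$ is semisimple.

(c) In Theorem 4.3 one cannot replace "semisimple" by "irreducible". By [L, Section 4] and [V], for large $N$ there is an irreducible $\mathrm Y(\mathfrak{sl}_N)$-module $V$ such that $V\otimes V$ has exactly two composition factors, and these are not isomorphic. Such a module $V\otimes V$ has no non-zero nilpotent endomorphism. So $I_{VV}$ is invertible by Proposition 4.1, although $V\otimes V$ is reducible.

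(d) For $k\ge3$, semisimplicity does not force the $I_{ij}$ to be invertible. Take $\mathfrak g=\mathfrak{sl}_2$ and $V=\mathbb C^2$. One of the modules $V\otimes V(1)$ and $V(1)\otimes V$ has a trivial quotient. The other has a three-dimensional irreducible quotient, whose tensor product with $V$ is irreducible [CP]. So $V\otimes V(1)\otimes V$ has irreducible quotients of dimensions $2$ and $6$, and is their direct sum. We do not know whether semisimplicity implies invertibility when $k=2$.

It remains to see that Theorem 4.4 contains [NT, Theorem 4.8]. Our operators $I_{ij}$ differ from those of [NT] by the flip and a non-zero scalar. By [NT, Proposition 4.7], the operator $I_{VV}$ is therefore scalar for every module $V$ attached to a skew Young diagram. So it is enough to prove the following statement, whose quantum affine version is known from [KKKO].

**Proposition 4.5.** *Suppose that all the $I_{ij}$ with $i<j$ are invertible, and that $I_{jj}$ is a scalar for all $j$ except possibly one. Then $W$ is irreducible.*

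*Proof.* The invertible intertwiners allow us to reorder the factors, so we may assume that the exceptional factor is the last one. We use induction on $k$; the case $k=1$ is trivial.

Put $V=V_1$ and $U=V_2\otimes\dots\otimes V_k$. The module $U$ is irreducible by the inductive assumption. The operator $R_{VU}(z)$ is the composition of the $R_{VV_j}(z)$. It is thus regular at $0$, with an invertible value $I$. Proposition 4.1 and the normalization also give $R_{VV}(0)=1$.

By Theorem 4.3, $W=V\otimes U$ is semisimple. Let $C$ be its irreducible summand containing the highest vector. It occurs only once; let $f$ be the projector onto it. Consider the intertwiner
$$(1\otimes R_{VU}(z))(R_{VV}(z)\otimes1):\ V(z)\otimes W\longrightarrow W\otimes V(z).$$
For generic $z$, the products of $V(z)$ with the irreducible summands of $W$ are irreducible, and non-isomorphic summands give different highest weights. Hence this intertwiner carries $1\otimes f$ to $f\otimes1$. Setting $z=0$, we get
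$$f\otimes1_V=1_V\otimes IfI^{-1}\quad\text{in }\operatorname{End}(V\otimes U\otimes V).$$

It follows that $f=1_V\otimes g$ for some $g\in\operatorname{End}U$. Thus $C=V\otimes U'$ for a non-zero subspace $U'\subset U$.

Let $\mathsf S$ and $\Delta$ be the antipode and the coproduct. For every $y\in\mathrm Y$ we have
$$1\otimes y=\sum(\mathsf S(y_{(1)})\otimes1)\,\Delta(y_{(2)}).$$
Each term on the right preserves $V\otimes U'$, so $U'$ is a submodule of $U$. Therefore $U'=U$ and $C=W$. $\square$
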